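\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{innerrestate}{Restatement of Theorem}
\newenvironment{restate}[1]{\renewcommand\theinnerrestate{#1}\innerrestate}{\endinnerrestate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\herdisc}{herdisc}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}

\title{Nearly Optimal Hereditary L2 Guarantees in Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given an $m\times n$ matrix $A$, discrepancy minimization asks for a coloring $x\in\{-1,+1\}^n$ that makes $Ax$ small. Larsen gave an $O((m+n)n^2)$ time algorithm whose coloring has $\ell_2$-discrepancy at most $O(\sqrt{\lg n})$ times the hereditary $\ell_2$-discrepancy of $A$. We achieve this guarantee with a randomized algorithm running in $\tO(\nnz(A)+n)$ time, where $\nnz(A)$ is the number of non-zero entries. Within the same time we also achieve Bansal's hereditary $\ell_\infty$ guarantee, for which the fastest previous algorithm took $\tO(\nnz(A)+n^{2.53})$ time and lost further logarithmic factors.

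We then show that the factor $\sqrt{\lg n}$ is nearly the best possible. If Learning with Errors is subexponentially hard, no polynomial time algorithm achieves a factor $o(\sqrt{\lg n/\lg\lg n})$. If it is hard for polynomial time, none achieves a constant factor. Both bounds also apply to approximating the value of the hereditary $\ell_2$-discrepancy.
\end{abstract}

\section{Introduction}
Let $A$ be a real $m\times n$ matrix, for instance the incidence matrix of $m$ sets over $n$ elements. A coloring is a vector $x\in\{-1,+1\}^n$. Its imbalance is measured by $\disc_\infty(A,x):=\|Ax\|_\infty$ or by $\disc_2(A,x):=\|Ax\|_2/\sqrt m$. For $p\in\{2,\infty\}$, the discrepancy and the hereditary discrepancy of $A$ are
$$
\disc_p(A):=\min_x\disc_p(A,x),\qquad \herdisc_p(A):=\max_J\disc_p(A_J),
$$
where $A_J$ consists of the columns with index in $J$.

Many central results bound the discrepancy over a whole class of matrices. Examples are Spencer's theorem~\cite{Spe} for bounded entries and the recent proof of the Koml\'os conjecture~\cite{GFL} for bounded columns. The monograph~\cite{BN} gives an account of the area. We are interested in guarantees that adapt to the given matrix.

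\paragraph{Constructive Discrepancy Minimization.}
It is NP-hard to approximate $\disc_p(A)$ within any finite factor~\cite{CNN}. Bansal~\cite{Ban} discovered that one can compete with the hereditary discrepancy instead. Using semidefinite programming, he found colorings with $\disc_\infty(A,x)=O(\lg(mn)\herdisc_\infty(A))$. The sharpest version, due to Jiang and Reis~\cite{JR}, has the factor $\sqrt{\lg m\lg n}$ and holds even against the determinant lower bound. Larsen~\cite{Lar23} reduced the running time to $\tO(mn^2+n^3)$ with the weaker factor $\lg n\lg^{3/2}m$. Deng, Li, Song and Weinstein~\cite{DLSW} obtained that factor in $\tO(\nnz(A)+n^{2.53})$ time. Nearly linear time algorithms are known for Spencer's bound~\cite{JSS,JRT} and for bounds in terms of column norms~\cite{ALS}, but these are not hereditary guarantees.

For the $\ell_2$ measure, the main theorem of Larsen~\cite{Lar} finds a coloring with $\disc_2(A,x)=O(\sqrt{\lg n}\cdot\herdisc_2(A))$ in $O((m+n)n^2)$ time. We are not aware of a later improvement of this factor, or of a lower bound showing that it must grow with $n$.

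\paragraph{Our Results Overview.}
The ideal form of Larsen's theorem would have nearly linear running time and a constant factor. We achieve the first goal. We show that the second is impossible under a standard lattice assumption, and that under a subexponential form of the assumption the exponent $1/2$ of $\lg n$ is optimal.

\paragraph{Previous Hereditary Discrepancy Bounds.}
Write $A_{X,J}$ for the submatrix with rows $X$ and columns $J$, and define
$$
D_\infty(A):=\max_{|X|=|J|\ge1}|\det A_{X,J}|^{1/|J|},\qquad
D_2(A):=\max_{|J|\ge 1}\sqrt{|J|}\,\det(A_J^TA_J)^{1/(2|J|)}.
$$
Our algorithm uses hereditary discrepancy only through the following two inequalities.

\begin{theorem}[Lov\'asz, Spencer and Vesztergombi~\cite{LSV}]\label{thm:lsv}
$D_\infty(A)\le2\herdisc_\infty(A)$.
\end{theorem}

\begin{theorem}[{Larsen~\cite[Theorem 6]{Lar}, applied to each $A_J$}]\label{thm:lar}
$D_2(A)\le\sqrt{8\pi em}\,\herdisc_2(A)$.
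\end{theorem}

Franks~\cite{Fra} showed that Theorem~\ref{thm:lar} can be off by a factor $\Omega(\sqrt{\lg n})$. This limits analyses based on determinants, but says nothing about other algorithms. On the hardness side, $\herdisc_\infty$ is NP-hard to approximate within $2-\eps$~\cite{AGH}. Lattice assumptions have been used to prove hardness of discrepancy minimization for Gaussian matrices~\cite{VV}, where the benchmark is the discrepancy and not the hereditary discrepancy.

\paragraph{Our Results.}
The matrix is given as a list of its non-zero entries, and our algorithms are charged unit cost for arithmetic on real numbers. The notation $\tO$ hides powers of $\lg(2mn)$. ``With high probability'' means with probability $1-(2mn)^{-c}$ for any desired constant $c$.

\begin{theorem}\label{thm:algo}
There is a randomized $\tO(\nnz(A)+n)$ time algorithm that, given an $m\times n$ matrix $A$ of rank $r\ge1$, with high probability finds colorings $x$ and $x'$ such that
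$$
\disc_2(A,x)=O\big(\sqrt{\lg 2r}\cdot\herdisc_2(A)\big),\qquad
\disc_\infty(A,x')=O\big(\sqrt{\lg 2m\,\lg 2r}\cdot\herdisc_\infty(A)\big).
$$
\end{theorem}

What is new here is the running time. If polynomial time is allowed, one can replace $n$ by $r$ by first moving to a vertex of $\{x\in[-1,1]^n:Ax=0\}$.

For the lower bound we use Regev's Learning with Errors problem~\cite{Reg}. In $\mathrm{LWE}(k,q)$ one must distinguish $(U,Us+e\bmod q)$ from $(U,v)$. Here $U\in\Z_q^{k^2\times k}$, $s\in\Z_q^k$ and $v\in\Z_q^{k^2}$ are uniform, and the entries of $e$ are independent centered Gaussians of variance $k$, rounded to integers. An algorithm \emph{solves} the problem if its advantage is at least $k^{-2}$ for all large $k$.
\begin{itemize}
\item \emph{Polynomial LWE assumption:} for primes $q=k^{O(1)}$, no randomized $k^{O(1)}$ time algorithm solves $\mathrm{LWE}(k,q)$.
\item \emph{Subexponential LWE assumption:} there is an $\alpha\in(0,1)$ such that for primes $q=k^{O(\lg k)}$, no randomized $2^{k^\alpha}$ time algorithm solves $\mathrm{LWE}(k,q)$.
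\end{itemize}
By~\cite{Reg}, each follows from the corresponding worst-case quantum hardness of approximating the length of a shortest lattice vector within a factor $qk^{O(1)}$.

Say that a randomized algorithm \emph{has factor} $\gamma(n)$ if on every rational matrix $A$ with $n$ columns it outputs, with probability at least $2/3$, a number in the interval $[\disc_2(A),\gamma(n)\herdisc_2(A)]$. An algorithm that finds a coloring with $\disc_2(A,x)\le\gamma(n)\herdisc_2(A)$ yields such a number. So does a $\gamma(n)$-approximation of $\herdisc_2(A)$.

\begin{theorem}\label{thm:hard}
Under the polynomial LWE assumption, no polynomial time algorithm has a constant factor. Under the subexponential LWE assumption, there is a $c>0$ such that no polynomial time algorithm has factor $c\sqrt{\lg n/\lg\lg n}$.
\end{theorem}

We do not close the remaining gap of $\sqrt{\lg\lg n}$, and we do not prove NP-hardness. Our hard instances are rational matrices and not incidence matrices.

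\section{Eigenvalue Bounds and Linear Systems}\label{sec:solver}
Larsen's algorithm moves a fractional coloring orthogonally to the top eigenvectors of $C^TC$, where $C$ consists of the uncolored columns. We cannot afford to write these eigenvectors down. We damp them instead, by multiplying with $(I+B^TB)^{-1}$ for a rescaled copy $B$ of $C$. This section shows that small hereditary discrepancy makes this multiplication fast.

\subsection{Eigenvalue Bounds}
\begin{definition}
A matrix $B$ is \emph{$\rho$-tame} if $\ln\det(I+t^2B^TB)\le\rho t$ for all $t>0$.
\end{definition}

The $j$'th singular value of such a matrix is $O(\rho/j)$. The next lemma is thus a variant of the eigenvalue bounds in~\cite{Lar}.

\begin{lemma}\label{lem:tame}
Let $C$ consist of $k$ columns of $A$. Then $C$ is $2\sqrt k\,D_2(A)$-tame. For every non-negative $w\in\R^m$, the matrix $\diag(w)^{1/2}C$ is $2\sqrt{k\|w\|_1}\,D_\infty(A)$-tame.
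\end{lemma}

\begin{proof}
For any $B$ with $k$ columns, $\det(I+t^2B^TB)=\sum_Jt^{2|J|}\det(B_J^TB_J)$, and at most $k^j/j!$ sets $J$ have size $j$. For $B=C$ and $|J|=j$ we have $\det(B_J^TB_J)\le D_2(A)^{2j}/j!$. For $B=\diag(w)^{1/2}C$, the Cauchy--Binet formula gives
$$
\det(B_J^TB_J)=\sum_{|X|=j}\det(C_{X,J})^2\prod_{i\in X}w_i\le\frac{D_\infty(A)^{2j}\|w\|_1^j}{j!}.
$$
Both claims now follow from $\sum_{j\ge0}a^{2j}/(j!)^2\le e^{2a}$ for $a\ge0$.
\end{proof}

\subsection{Solving Tame Systems}
\begin{lemma}\label{lem:solver}
Suppose we are given $1\le\rho\le(2mn)^{O(1)}$ and a $\rho$-tame $m\times k$ matrix $B$ with $k\le n$ and at most $s\ge1$ non-zeros per column. In $\tO(s(k+\rho))$ time we can, with high probability, build a representation of a symmetric matrix $R$ with
$$
\tfrac12(I+B^TB)^{-1}\preceq R\preceq(I+B^TB)^{-1}.
$$
Multiplying a vector by $R$ takes $\tO(s(k+\rho))$ time.
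\end{lemma}

The proof combines recursive Chebyshev preconditioning~\cite{AV,ST} with sampling along a chain of decreasing regularizers~\cite{KLMMS}. The closest earlier work is by Derezi\'nski and Sidford~\cite{DS}, who use such chains for dense systems and pay a term quadratic in the dimension. In the sparse setting the recursion is critical: each level costs half as much as the next, so it may be called only twice. We therefore make exactly two calls and let the quality of the preconditioner deteriorate slowly from level to level.

We use two standard facts. In both, $\xi\in(0,1/2)$ is the failure probability.

\emph{Sketching}~\cite{Ach}. For any $N$ vectors, a scaled random sign matrix $\Pi$ with $O(\lg(N/\xi))$ rows preserves all their squared norms within $1\pm1/3$. As in~\cite{SS}, this lets us estimate the numbers $\|Fv_i\|_2^2$ within a factor $2$: compute $\Pi F$ by $\tO(1)$ multiplications with $F^T$, and then spend $\tO(1)$ time per non-zero of the $v_i$.

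\emph{Sampling} (the matrix Chernoff bound~\cite{Tro}). Let $M=\lambda I+\sum_ib_ib_i^T$ be $m\times m$, with $\lambda>0$, and let $0<\eps\le1$. Put each $i$ in a set $S$ independently with probability $\pi_i\ge\min\{1,c\,\eps^{-2}\lg(m/\xi)\,b_i^TM^{-1}b_i\}$, for a large absolute constant $c$. Then
\begin{equation}\label{eq:sample}
\tilde M:=(1-\eps/3)^{-1}\Big(\lambda I+\sum_{i\in S}b_ib_i^T/\pi_i\Big)\quad\text{satisfies}\quad M\preceq\tilde M\preceq(1+\eps)M.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:solver}]
Call a symmetric matrix $Z$ a \emph{$\kappa$-inverse} of $M\succ0$ if $M^{-1}\preceq Z\preceq\kappa M^{-1}$. In that case
\begin{equation}\label{eq:cheb}
\frac{(1+\kappa)Z-ZMZ}{\kappa}\ \text{ is an $f(\kappa)$-inverse of $M$, where }\ f(\kappa):=\frac{(1+\kappa)^2}{4\kappa}\le\frac\kappa4+1.
\end{equation}
Indeed, the eigenvalues of $M^{1/2}ZM^{1/2}$ lie in $[1,\kappa]$, and $z\mapsto z(1+\kappa-z)/\kappa$ maps this interval into $[1,f(\kappa)]$. Applying the matrix in~\eqref{eq:cheb} takes two multiplications by $Z$ and one by $M$.

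Discard the zero rows of $B$, which leaves at most $sk$ rows, and let $b_1,\dots,b_k$ be the columns. Put $L=\lceil\lg2\rho\rceil$, $\eps=1/L$ and
$$
M_j=4^{L-j}I+BB^T\qquad(j=0,\dots,L).
$$
Let $\kappa_0=2$ and $\kappa_j=(1+\eps)^2(\kappa_{j-1}+1)$. By induction, $\kappa_j\le(1+\eps)^{2j}(j+2)=O(L)$. We build a $\kappa_j$-inverse $Z_j$ of every $M_j$.

\emph{Construction.} Tameness at $t=1/\|B\|$ gives $\|B\|\le\rho/\ln2\le2^L$ for the operator norm. Hence we may take $Z_0=4^{-L}I$.

Given $Z_{j-1}$, let $Y=4Z_{j-1}$. Since $M_j\preceq M_{j-1}\preceq4M_j$, this is a $4\kappa_{j-1}$-inverse of $M_j$. Therefore
$$
b_i^TYM_jYb_i=4^{L-j}\|Yb_i\|_2^2+\|B^TYb_i\|_2^2
$$
is within a factor $O(L^2)$ of $b_i^TM_j^{-1}b_i$. Sketching thus gives upper bounds on all the numbers $b_i^TM_j^{-1}b_i$ that are tight within $O(L^2)$. If $\sigma$ ranges over the singular values of $B$, then $z/(1+z)\le\ln(1+z)$ and tameness give
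$$
\sum_ib_i^TM_j^{-1}b_i=\sum_\sigma\frac{\sigma^2}{\sigma^2+4^{L-j}}\le\ln\det(I+4^{j-L}B^TB)\le\rho2^{j-L}\le2^j.
$$
So with high probability,~\eqref{eq:sample} yields a matrix $\tilde M_j$ that uses $\tO(2^j)$ columns and satisfies $M_j\preceq\tilde M_j\preceq(1+\eps)M_j$.

Now $Y$ is a $\kappa'$-inverse of $\tilde M_j$ for $\kappa'=4(1+\eps)\kappa_{j-1}$. Define
$$
Z_j=(1+\eps)\,\frac{(1+\kappa')Y-Y\tilde M_jY}{\kappa'}.
$$
By~\eqref{eq:cheb},
$$
M_j^{-1}\preceq(1+\eps)\tilde M_j^{-1}\preceq Z_j\preceq(1+\eps)f(\kappa')\tilde M_j^{-1}\preceq\kappa_jM_j^{-1}.
$$

\emph{Cost.} Let $U_j$ be the set of rows in which some column sampled at a level $\le j$ is non-zero. Then $|U_j|=\tO(s2^j)$. By induction, $\tilde M_j$ and $Z_j$ are each the direct sum of a $U_j\times U_j$ block and a known multiple of the identity. The time $T_j$ to apply the block of $Z_j$ thus satisfies $T_j\le2T_{j-1}+\tO(s2^j)$, with the same hidden factor for all $j$. This gives $T_j=\tO(s2^j)$. As $2^L\le4\rho$, each full matrix $Z_j$ can be applied in $\tO(s(k+\rho))$ time. The construction makes $\tO(1)$ such applications.

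\emph{Accuracy.} Note that $f(\kappa)-1\le\min\{(\kappa-1)/4,(\kappa-1)^2\}$. Starting from $Z_L$, iterate~\eqref{eq:cheb} with $M=M_L$. After $O(\lg2L)$ iterations we have a $(1+\zeta)$-inverse $Z$ of $M_L$ with $\zeta=1/(2+2\cdot4^L)$, and the cost has grown by a factor $(2L)^{O(1)}$. Set $R=I-B^TZB$. Since $(I+B^TB)^{-1}=I-B^TM_L^{-1}B$, we get
\[
0\preceq(I+B^TB)^{-1}-R\preceq\zeta B^TM_L^{-1}B\preceq\zeta I\preceq\tfrac12(I+B^TB)^{-1}.\qedhere
\]
\end{proof}

\section{Discrepancy Minimization in Nearly Linear Time}\label{sec:algo}
In this section we prove our algorithmic result.

\begin{restate}{\ref{thm:algo}}
There is a randomized $\tO(\nnz(A)+n)$ time algorithm that, given an $m\times n$ matrix $A$ of rank $r\ge1$, with high probability finds colorings $x$ and $x'$ such that $\disc_2(A,x)=O(\sqrt{\lg 2r}\cdot\herdisc_2(A))$ and $\disc_\infty(A,x')=O(\sqrt{\lg 2m\,\lg 2r}\cdot\herdisc_\infty(A))$.
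\end{restate}

Like Bansal~\cite{Ban}, we run a random walk on fractional colorings. Our walk stays in the open cube and has only polylogarithmically many rounds. Fix $p\in\{2,\infty\}$, and assume for now that we know a number $h$ with $D_p(A)\le h\le2D_p(A)$.

\subsection{Partial Coloring}
The steps of the walk have the form $Rg$, where $g$ is a vector of random signs and $R$ comes from the next lemma.

\begin{lemma}\label{lem:step}
Let $1\le\beta\le\sqrt{\lg2n}$, and let $C$ consist of $k$ columns of $A$, each with at most $s\ge1$ non-zeros. In $\tO(sk)$ time we can, with high probability, build a symmetric matrix $0\preceq R\preceq I$ that can be applied in $\tO(sk)$ time and satisfies:
\begin{enumerate}
\item $\tr R\ge\frac12\max\{e^{-9\beta^2}k,\ k-r\}$.
\item If $p=2$, then $\|CR\|_F^2\le8h^2/\beta^2$. If $p=\infty$, every row of $CR$ has squared length at most $8h^2/\beta^2$.
\end{enumerate}
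\end{lemma}

\begin{proof}
Rescale $A$ so that $h=\beta$. We will choose weights $w$ such that $B=\diag(w)^{1/2}C$ is $9\beta^2k$-tame, and take $R$ from Lemma~\ref{lem:solver}. With $M=I+B^TB$, we then have
\begin{equation}\label{eq:RMR}
\tfrac14M^{-1}\preceq RMR\preceq M^{-1}\preceq I\qquad\text{and}\qquad R^2\preceq RMR.
\end{equation}
The AM--GM inequality gives $\tr M^{-1}\ge k(\det M)^{-1/k}\ge e^{-9\beta^2}k$. Also $\tr M^{-1}\ge k-r$, because $M$ is the identity on the kernel of $C$. This proves the first property.

For $p=2$, take $B=\sqrt k\,C$, which is $2\beta k$-tame by Lemma~\ref{lem:tame}. Then $k\|CR\|_F^2\le\tr(RMR)\le k$.

For $p=\infty$ we reweight the rows, in the spirit of John ellipsoid computations~\cite{CCLY} and of the treatment of long rows in~\cite{Lar23,DLSW}. Let $v_i$ be the rows of $C$ and $\tau_i=v_i^TM^{-1}v_i$. Start with all $w_i=k/m$ and with all non-zero rows \emph{active}. Repeat the following pass until no row is active, and return the last $R$.
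\begin{quote}
Build $R$ for the current weights. Sketch the numbers $v_i^TRMRv_i=\|Rv_i\|_2^2+\|BRv_i\|_2^2$ to obtain, by~\eqref{eq:RMR}, estimates $\hat\tau_i\in[\tau_i/8,\tau_i]$. Deactivate each active row with $\hat\tau_i<1$, and double the weight of every other active row.
\end{quote}
Since $M$ only grows, an inactive row keeps $\tau_i\le8$. The last pass changes no weight, so~\eqref{eq:RMR} gives $\|Rv_i\|_2^2\le8$ for all $i$. From $w_iv_iv_i^T\preceq M$ we get $w_i\tau_i\le1$. Thus a weight is doubled only while it is at most $1$, and there are at most $\lg m+2$ passes.

It remains to check that $B$ stays tame. Write $W=\|w\|_1$. A pass adds to $M$ a matrix $F$ with $0\preceq F\preceq M$. As $\ln(1+z)\ge z/2$ on $[0,1]$, this increases $\ln\det M$ by at least
$$
\tfrac12\tr(M^{-1}F)=\tfrac12\sum_{i\text{ doubled}}w_i\tau_i,
$$
which is at least half the increase in $W$. With Lemma~\ref{lem:tame}, we conclude that $(W-k)/2\le\ln\det M\le2\beta\sqrt{kW}$ after every pass. Hence $\sqrt{W/k}\le(2+\sqrt5)\beta$, and $B$ is $9\beta^2k$-tame by Lemma~\ref{lem:tame}.
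\end{proof}

Let $\delta=(2\ln n+50)^{-1/2}$. One round of the walk updates $x\in(-1,1)^n$ as follows.

\paragraph{Round($x,\beta,k_0$):}
\begin{enumerate}
\item Split the coordinates into the classes $K_\ell=\{i:2^{-\ell-1}<1-|x_i|\le2^{-\ell}\}$ for $\ell\ge0$.
\item For each class with $|K_\ell|\ge k_0$, independently:
\begin{enumerate}
\item Let $J\subseteq K_\ell$ index the $k=\lceil|K_\ell|/2\rceil$ columns with the fewest non-zeros. Obtain $R$ from Lemma~\ref{lem:step} with $C=A_J$.
\item Draw a uniform $g\in\{-1,+1\}^k$. Let $u=Rg$ if $\|Rg\|_\infty\le1/\delta$, and $u=0$ otherwise.
\item Add $\delta2^{-\ell-2}u$ to the coordinates of $x$ in $J$.
\end{enumerate}
\end{enumerate}

\paragraph{Correctness.}
Each coordinate moves by less than half its distance to $\{-1,+1\}$, so $x$ stays in the open cube. In the analysis we replace any failed construction of $R$ by a correct one. With high probability this changes nothing. We measure progress by $\Phi(x)=\sum_i\sqrt{1-x_i^2}$.

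\begin{lemma}\label{lem:round}
Suppose that $\beta=k_0=1$ or that $k_0\ge4r$, and let $y$ be the change of $x$ in one round. Then $\E y=0$, and for an absolute constant $c_0\in(0,1)$:
\begin{enumerate}
\item $\E\Phi(x+y)\le\Phi(x)-c_0\delta^2\big(\Phi(x)-5(k_0-1)\big)$.
\item If $p=2$, then $\E\|Ay\|_2^2\le\delta^2h^2/\beta^2$.
\item If $p=\infty$, then $\E e^{t(Ay)_i}\le e^{t^2\delta^2h^2/(2\beta^2)}$ for every row $i$ and all real $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition on the matrices $R$. The vectors $u$ of different classes are independent and symmetrically distributed, so $\E y=0$. For each class and each row $v$ of $C$,
$$
\E\|Cu\|_2^2\le\|CR\|_F^2,\qquad
\E e^{t\langle v,u\rangle}=\E\cosh(t\langle v,u\rangle)\le\E\cosh(t\langle Rv,g\rangle)\le e^{t^2\|Rv\|_2^2/2}.
$$
The last two claims follow from Lemma~\ref{lem:step} and $\sum_{\ell\ge0}8\cdot4^{-\ell-2}\le1$.

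For the first claim, consider a class that moves. Either hypothesis gives $\tr R\ge e^{-9}k/2$, so $\E\|Rg\|_2^2\ge(\tr R)^2/k\ge e^{-18}k/4$. The rows of $R$ have length at most $1$, so Hoeffding's inequality gives $\Pr[\|Rg\|_\infty>1/\delta]\le2ne^{-1/(2\delta^2)}=2e^{-25}$. Since always $\|Rg\|_2^2\le k$, we get $\E\|u\|_2^2\ge e^{-18}k/8$.

The second derivative of $\sqrt{1-z^2}$ is $-(1-z^2)^{-3/2}$. Along the move of a coordinate in $K_\ell$ we have $1-z^2\le4\cdot2^{-\ell}$, so this derivative is at most $-2^{3\ell/2}/8$. By Taylor's theorem, the contribution of $K_\ell$ to $\Phi$ drops in expectation by at least
$$
\frac{2^{3\ell/2}}{16}\,\delta^24^{-\ell-2}\,\E\|u\|_2^2=\Omega\big(\delta^22^{-\ell/2}|K_\ell|\big).
$$
The contribution itself is at most $\sqrt2\cdot2^{-\ell/2}|K_\ell|$, so it loses a $c_0\delta^2$ fraction. The classes that do not move contribute at most $(k_0-1)\sqrt2\sum_\ell2^{-\ell/2}\le5(k_0-1)$ in total.
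\end{proof}

\paragraph{Running Time.}
Suppose the densest column of $A_J$ has $s$ non-zeros. At least $|K_\ell|-k+1\ge k$ columns in $K_\ell$ have $s$ or more non-zeros, so $sk\le\nnz(A_{K_\ell})$. Summing Lemma~\ref{lem:step} over the classes, a round takes $\tO(\nnz(A)+n)$ time.

\subsection{The Final Algorithm}
Assume that we also know an integer $\hat r\in[r,2r]$. Start from $x=0$ and do the following.
\begin{enumerate}
\item Run $\lceil\ln(2n)/(c_0\delta^2)\rceil$ rounds with $\beta=\sqrt{\lg2n}$ and $k_0=4\hat r$.
\item Run $\lceil\ln(21\hat r)/(c_0\delta^2)\rceil$ rounds with $\beta=k_0=1$.
\item Output a coloring $\chi$ nearest to $x$.
\end{enumerate}
There are $O(\lg^22n)$ rounds, and initially $\Phi=n$. By Lemma~\ref{lem:round}, $\E\Phi\le20\hat r+1$ after the first phase and $\E\Phi\le1$ after the second. The sum of $\delta^2h^2/\beta^2$ over all rounds is $V=O(h^2\lg2r)$.

The walk is a martingale. For $p=2$ this gives $\E\|Ax\|_2^2\le V$. For $p=\infty$ it gives $\E e^{t(Ax)_i}\le e^{t^2V/2}$ for all $i$ and $t$, and hence $\E\|Ax\|_\infty\le\sqrt{2V\ln2m}$.

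Let $\Delta$ be the largest $\ell_p$ norm of a column of $A$. The definition of $D_p$ and Hadamard's inequality give $\Delta\le D_p(A)\le\sqrt n\Delta$. The final rounding therefore costs
$$
\|A(\chi-x)\|_p\le\Delta\sum_i(1-|x_i|)\le h\,\Phi(x).
$$
Thus $\E\|A\chi\|_2=O(D_2(A)\sqrt{\lg2r})$ for $p=2$, and $\E\|A\chi\|_\infty=O(D_\infty(A)\sqrt{\lg2m\lg2r})$ for $p=\infty$. By Markov's inequality and Theorems~\ref{thm:lsv} and~\ref{thm:lar}, one run meets the required bound with probability at least $1/2$.

Finally, we do not need to know $h$ and $\hat r$. We try the $O(\lg^22n)$ pairs in which $h/\Delta\le2\sqrt n$ and $\hat r\le2n$ are among $1,2,4,\dots$. We make $O(\lg2mn)$ runs for each pair, abort any run that exceeds the time bound, and return the best coloring found. This proves Theorem~\ref{thm:algo}.

\section{Hardness of Hereditary $\ell_2$ Guarantees}\label{sec:hard}
We now turn to the lower bound.

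\begin{restate}{\ref{thm:hard}}
Under the polynomial LWE assumption, no polynomial time algorithm has a constant factor. Under the subexponential LWE assumption, there is a $c>0$ such that no polynomial time algorithm has factor $c\sqrt{\lg n/\lg\lg n}$.
\end{restate}

The parity of a sum of signs does not depend on the coloring. We build a quadratic form that, in one case, is small somewhere in every parity class of $\Z^N$. In a computationally indistinguishable case, it is large throughout almost every parity class. We then place this form at every node of a tree of depth $L$. In the second case every level contributes a constant to $\|Ax\|_2^2$. In the first case we show that all levels together contribute only a constant, whichever columns are deleted.

Throughout, $k$ is large, $2\le L\le k$, and $o(1)$ refers to $k\to\infty$. Put
$$
N=k^2,\qquad d=\Big\lfloor\frac N{40\lg N}\Big\rfloor,\qquad g=\Big\lfloor\frac N{100}\Big\rfloor,\qquad\tau_0=\lceil\lg L\rceil,\qquad Q=N^{251\tau_0},
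$$
and let $q$ be the least prime above $QN^2$. Thus $q=k^{O(\lg L)}$.

The input of the reduction is a matrix $M\in\{0,\dots,q-1\}^{N\times d}$. It is either \emph{uniform} or \emph{lossy}. The latter means that $M=US+E\bmod q$, where $U\in\Z_q^{N\times k}$ and $S\in\Z_q^{k\times d}$ are uniform and $E$ consists of independent LWE errors. Lossy matrices are a standard device in cryptography; see~\cite{GKPV}.

\subsection{A Quadratic Form}
Let $G$ be an $N\times g$ matrix in which each row is the sum of $8$ independent uniformly random standard basis vectors. Its purpose is to compensate for deleted columns. The next lemma is the usual unique neighbor argument for expander codes~\cite{SiS}, carried out over the integers.

\begin{lemma}\label{lem:repair}
There is an absolute constant $\eta\in(0,1/2)$ such that the following holds with probability $1-o(1)$. For every $T\subseteq[N]$ with $|T|\le\eta N$ and every $v\in\Z^T$, there is a $w\in\Z^g$ with $(Gw)_T=v$ and $\|w\|_\infty\le N^4\|v\|_\infty$.
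\end{lemma}

\begin{proof}
If the $8t$ choices made by $t$ rows hit fewer than $6t$ columns, then at least $2t$ of them repeat an earlier choice. The probability that this happens for some set of $t$ rows is at most
$$
(eN/t)^t\,2^{8t}\,(8t/g)^{2t}\le(c_1t/N)^t
$$
for an absolute constant $c_1>1$. With $\eta=1/(2c_1)$, the sum over $1\le t\le\eta N$ is $O(1/N)$. Outside this event, every $T$ with $|T|\le\eta N$ hits at least $4|T|$ columns exactly once. So at least half the rows of $T$ have a \emph{private} column, where that row has a $1$ and all other rows of $T$ have a $0$.

We show by induction on $j$ that $\|w\|_\infty\le10^j\|v\|_\infty$ is achievable when $|T|<2^j$. The case $j=0$ is trivial. For $j>0$, first find a solution $w'$ for the rows that have no private column. Then correct each remaining row $i$ by adding $v_i-(Gw')_i$ at one of its private columns. The result has $\|w\|_\infty\le9\|w'\|_\infty+\|v\|_\infty$, which completes the induction. Finally take $j=\lfloor\lg N\rfloor$.
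\end{proof}

Write $\bar M=(2/q)M$, and define for $z\in\R^N$
$$
\psi(z)=\min_{y\in\R^d,\ w\in\R^g}\ \|z-\bar My-Gw\|_2^2+\|y\|_2^2/Q^2.
$$
This is the squared distance from $(z,0)$ to the rational subspace $\{(\bar My+Gw,\,y/Q)\}$ of $\R^{N+d}$. Hence $\psi(z)=\|Pz\|_2^2$, where $P$ consists of the first $N$ columns of the projection onto the orthogonal complement of this subspace. The matrix $P$ is rational and computable in polynomial time. Clearly $\psi(z)\le\|z\|_2^2$ and $\psi(z+Gw)=\psi(z)$.

\begin{lemma}\label{lem:yes}
If $M$ is uniform, the following holds with probability $1-o(1)$. For every integer $1\le\tau\le\tau_0$, every $a\in\{0,1\}^N$ and every $T\subseteq[N]$ with $|T|\le\eta N$, there is a $z\in\Z^N$ with
$$
z\equiv a\pmod2,\qquad z_T=a_T,\qquad\|z\|_\infty\le N^{256\tau},\qquad\psi(z)\le2^{-\tau}N.
$$
\end{lemma}

\begin{proof}
Fix $\tau$ and $a$, and let $K=N^{250\tau}<q$. Distinct vectors $y\in\{1\}\times[K]^{d-1}$ are pairwise linearly independent modulo $q$. So the vectors $My\bmod q$ are uniform and pairwise independent. Call $y$ \emph{good} if $(\bar My)_i\in[a_i,a_i+2^{-\tau})$ modulo $2$ for all $i$. Each $y$ is good with probability at least $2^{-(\tau+2)N}$. Since $d-1\ge N/(50\lg N)$, there are $K^{d-1}\ge2^{5\tau N}$ candidates. By Chebyshev's inequality, none is good with probability at most $2^{(2-4\tau)N}$. The sum of this over all $a$ and $\tau$ is $o(1)$.

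Take a good $y$ and let $z'=\lfloor\bar My\rfloor$. Then $z'\equiv a\pmod2$, the entries of $z'$ lie in $[0,2dK]$, and
$$
\psi(z')\le4^{-\tau}N+dK^2/Q^2\le2\cdot4^{-\tau}N\le2^{-\tau}N.
$$
Apply Lemma~\ref{lem:repair} with $v=(a-z')_T/2$, and put $z=z'+2Gw$. This preserves the parities and the value of $\psi$, and it makes $z_T=a_T$. Moreover $\|z\|_\infty\le2dK+16N^4dK\le N^6K\le N^{256\tau}$.
\end{proof}

\begin{lemma}\label{lem:no}
If $M$ is lossy, then with probability $1-o(1)$ at most $2^{N/4}$ classes of $\Z^N$ modulo $2$ contain a vector $z$ with $\psi(z)\le N/1600$.
\end{lemma}

\begin{proof}
With probability $1-o(1)$, all entries of $E$ are at most $k$ in absolute value. Suppose $z\in\Z^N$ has $\psi(z)\le N/1600$. Let $y,w$ attain the minimum and put $v=\bar My+Gw$. Write $y=y'+y''$ with $y'\in\Z^d$ and $y''\in[0,1)^d$. From $\|y\|_2\le Q\sqrt N$ we get $\|y'\|_1\le2QN$. We approximate the three parts of $v$ modulo $2$, each within $1/12$ in every coordinate.
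\begin{itemize}
\item We have $\bar My'\equiv(2/q)USy'+(2/q)Ey'$. The first term takes at most $q^k$ values modulo $2$. The entries of the second are at most $4kQN/q\le4/k$ in absolute value.
\item Round $y''$ down to multiples of $1/(24d)$. This leaves $(24d)^d$ possibilities. It changes each entry of $\bar My''$ by at most $1/12$, since the entries of $\bar M$ lie in $[0,2)$.
\item Reduce $w$ modulo $2$ and round it down to multiples of $1/96$. This leaves $192^g$ possibilities and changes each entry of $Gw$ by at most $8/96$ modulo $2$.
\end{itemize}
So modulo $2$, the vector $v$ is within $1/4$ in every coordinate of a point $v^*$ from a fixed list. The length of the list is at most
$$
q^k(24d)^d192^g\le2^{O(k\lg^2k)}\cdot2^{N/40}\cdot2^{0.08N}\le2^{N/8}.
$$
At most $N/100$ coordinates have $|z_i-v_i|\ge1/4$. In every other coordinate, $z_i$ is at distance less than $1/2$ from $v_i^*$ modulo $2$, so $v^*_i$ determines its parity. Thus $z\bmod2$ lies in one of $2^{N/8}$ Hamming balls of radius $N/100$. Each such ball has at most $2^{N/8}$ points.
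\end{proof}

\subsection{The Matrix}
Define the absolute constants $\theta=\eta/8$ and $\mu=\lceil\lg(4/\theta)\rceil$. Let $\Gamma=N^{256\mu}$ and $b=16N\Gamma$. Take the complete $b$-ary tree of depth $L$, and give a node $u$ of depth $j$ the weight $\omega(u)=b^{-j}$. The internal nodes have total weight $L$. A set of nodes in which none is an ancestor of another has total weight at most $1$.

Among the children of each internal node, form $N$ disjoint \emph{groups} of $4\Gamma$ consecutive children. Call the other $12N\Gamma$ children \emph{free}. For a vector $x$ indexed by the leaves, let the $i$'th coordinate of $z_u(x)\in\R^N$ be the sum of $x$ over the leaves in the subtrees of the $i$'th group of $u$. Let $A_0$ be the matrix with one column per leaf and, for each internal node $u$, a block of rows computing $\sqrt{\omega(u)/N}\,Pz_u(x)$. It is rational because $b$ and $N$ are squares, and
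\begin{equation}\label{eq:cost}
\|A_0x\|_2^2=\sum_{u\text{ internal}}\omega(u)\,\psi(z_u(x))/N.
\end{equation}
The reduction outputs the matrix $A$ obtained by keeping each column of $A_0$ independently with probability $1/2$. It takes $k^{O(L)}$ time. Let $m$ be the number of rows of $A$.

\begin{lemma}\label{lem:large}
If $M$ is lossy, then $m\disc_2(A)^2\ge L/3200$ with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Extend colorings by zeros on the deleted columns. The class of $z_u(x)$ modulo $2$ is the same for all colorings $x$, and it is uniform over the choice of columns. So it is one of the classes counted in Lemma~\ref{lem:no} with probability at most $2^{-3N/4}$. By Markov's inequality, with probability $1-o(1)$ the nodes where this happens have total weight at most $L/2$. The other nodes contribute at least $(L/2)/1600$ to~\eqref{eq:cost}.
\end{proof}

\begin{lemma}\label{lem:small}
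If $M$ is uniform, then $m\herdisc_2(A)^2\le C_0:=10/\theta+1$ with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Assume the conclusion of Lemma~\ref{lem:yes}, and let $J$ be any set of leaves. We find a vector $x$ that is $\pm1$ on $J$ and zero elsewhere, with $\|A_0x\|_2^2\le C_0$.

\emph{Rich nodes.} Let $n_u$ be the number of leaves of $J$ in the subtree of $u$. Call $u$ \emph{empty} if $n_u=0$, and \emph{$0$-rich} otherwise. Call $u$ \emph{$(t+1)$-rich} if it is internal and at most $\theta b=2\eta N\Gamma$ of its children are not $t$-rich. By induction, a $(t+1)$-rich node is $t$-rich. For non-empty $u$, let $t(u)$ be the largest $t$ for which $u$ is $t$-rich.

Let $W_t$ be the total weight of the non-empty nodes that are not $t$-rich, so $W_0=0$. The leaves contribute at most $1$ to $W_{t+1}$. If an internal node $u$ contributes to $W_{t+1}$, then its children that are not $t$-rich have total weight more than $\theta\omega(u)$. Each of these children is either counted in $W_t$ or is an empty node with a non-empty parent. No node of the latter kind is an ancestor of another, so their total weight is at most $1$. Hence $W_{t+1}\le1+(W_t+1)/\theta$. It follows that $W_{t+1}+1\le(2/\theta)(W_t+1)$, and so
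\begin{equation}\label{eq:W}
W_t\le(2/\theta)^t.
\end{equation}

\emph{Admissible sums.} An integer $\sigma$ is \emph{admissible} for a non-empty node $u$ if $\sigma\equiv n_u\pmod2$ and $|\sigma|\le2\Gamma^{t(u)}$. For an empty node, only $0$ is admissible. Working down from the root, we assign to every node an admissible value $\sigma_u$ such that the values of the children of $u$ sum to $\sigma_u$. The values at the leaves form the vector $x$.

Consider a set of siblings, and choose an admissible value for each. The totals that can be reached form an arithmetic progression with difference $2$ that is symmetric about $0$. It contains whichever of $0$ and $1$ has the right parity. If $j$ of the siblings are $t$-rich, it contains every integer of the right parity with absolute value at most $j\Gamma^t$.

Give the root any admissible value. Empty nodes pass zeros to their children and contribute nothing to~\eqref{eq:cost}. Now let $u$ be a non-empty internal node whose value has been chosen.

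\emph{Case $t(u)=0$.} By symmetry, assume $\sigma_u\in\{0,1,2\}$. Give the leaves of $J$ below $u$ the provisional signs $+,-,+,\dots$ from left to right, and flip the last sign if $\sigma_u=2$. The total is $\sigma_u$, and all prefix sums lie in $\{0,1,2\}$. Assign to each child the sum of the provisional signs in its subtree. These values are admissible and all group sums lie in $[-2,2]$. Hence $\psi(z_u(x))\le4N$.

\emph{Case $t=t(u)\ge1$.} Let $T$ be the set of groups with fewer than $2\Gamma$ children that are $(t-1)$-rich. Each such group has more than $2\Gamma$ children that are not, so $|T|\le\eta N$. Let $a_i\in\{0,1\}$ be the parity of the number of leaves of $J$ in the subtrees of group $i$. Lemma~\ref{lem:yes} with $\tau=\min\{\mu t,\tau_0\}$ gives a vector $z\equiv a\pmod 2$ with $z_T=a_T$, $\|z\|_\infty\le\Gamma^t$ and
$$
\psi(z)\le\big((\theta/4)^t+1/L\big)N.
$$
Every group $i$ can reach the total $z_i$. For $i\in T$ this holds because $z_i=a_i$, and for $i\notin T$ because $|z_i|\le2\Gamma\cdot\Gamma^{t-1}$. The free children must then reach the total $\sigma_u-\sum_iz_i$. This number has the right parity and absolute value at most $(N+2)\Gamma^t$. At least $10N\Gamma$ free children are $(t-1)$-rich, so they can reach it. We obtain $z_u(x)=z$.

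\emph{Total cost.} The nodes with $t(u)=t$ have total weight at most $W_{t+1}$, and all internal nodes have total weight $L$. By~\eqref{eq:cost} and~\eqref{eq:W},
\[
\|A_0x\|_2^2\le4\cdot\frac2\theta+\sum_{t\ge1}\Big(\frac2\theta\Big)^{t+1}\Big(\frac\theta4\Big)^t+L\cdot\frac1L=\frac{10}\theta+1.\qedhere
\]
\end{proof}

\subsection{The Final Reduction}
Suppose that a polynomial time algorithm has factor $\gamma$. With probability $1-o(1)$, the number of columns of $A$ satisfies $b^L/4\le n\le b^L$. Suppose $L$ is chosen so that for all such $n$,
\begin{equation}\label{eq:gap}
C_0\,\gamma(n)^2<L/3200.
\end{equation}
Given $M$, build $A$, run the algorithm, and accept if its output $\nu$ has $0\le\nu<\sqrt{L/(3200m)}$. By Lemma~\ref{lem:small}, we accept a uniform $M$ with probability at least $2/3-o(1)$. By Lemma~\ref{lem:large}, we accept a lossy $M$ with probability at most $1/3+o(1)$.

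A hybrid argument turns this test into an algorithm for LWE. Given a challenge $(U,v)$, choose $i\in[d]$ uniformly. Let the first $i-1$ columns of $M$ be fresh vectors $Us+e\bmod q$, let column $i$ be $v$, and let the other columns be uniform. The acceptance probabilities telescope, so the advantage is at least $(1/3-o(1))/d\ge k^{-2}$. We have solved $\mathrm{LWE}(k,q)$ with $q=k^{O(\lg L)}$ in time $k^{O(L)}$.

If $\gamma$ is constant, then a constant $L$ satisfies~\eqref{eq:gap}. This contradicts the polynomial LWE assumption.

For the second statement, take $L=\lfloor k^{\alpha/2}\rfloor$. Then $q=k^{O(\lg k)}$, and the running time is below $2^{k^\alpha}$ for large $k$. We have $\lg n=O(L\lg k)$ and $\lg\lg n\ge\lg L=\Omega(\alpha\lg k)$, so $\lg n/\lg\lg n=O(L/\alpha)$. Hence~\eqref{eq:gap} holds for $\gamma(n)=c\sqrt{\lg n/\lg\lg n}$ when $c$ is a small enough multiple of $\sqrt\alpha$. This contradicts the subexponential LWE assumption and proves Theorem~\ref{thm:hard}.

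\end{document}
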